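# Prescribed singular sets of area-minimizing hypersurfaces in Euclidean space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed hypersurface of $\mathbb R^d$ is, after an arbitrarily small isotopy, the singular set of an area-minimizing hypersurface in a ball of flat $\mathbb R^{d+15}$. The tangent cones are cylindrical, and the examples form infinite-dimensional families. The codimension-two skeleton of any Euclidean reflection arrangement also occurs as a singular set. In particular, isolated singularities of area-minimizing hypersurfaces in $\mathbb R^{16}$ have infinitely many topological types.

## 1. Introduction

### Previous results

The singular set of an $n$-dimensional area-minimizing hypersurface is $(n-7)$-rectifiable, by work of Federer, Simon and Naber–Valtorta [NV]. Which sets occur?

Much is known if the metric may be changed. N. Smale [Sm3] realized spheres and tori. Simon [Si] realized arbitrary closed subsets of a linear subspace by stable hypersurfaces, which Liu [Li] proved to be minimizing. See also Halavati–Spolaor [HaS].

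For the **Euclidean** metric, the known constructions give:

- isolated conical singularities [CHS, HS, Sm1], including new cones of Cui [Cu2] and Zhang [Zh];
- products, and Smale's equivariant examples [Sm2];
- isolated singularities with cylindrical tangent cone (Székelyhidi [Sz]);
- particular algebraic cones with nonisolated singularities (Cui [Cu1]).

As recorded in [MP], Simon asked in the 1980s for a construction, in the spirit of [CHS], of families of non-product minimal submanifolds with nonisolated singularities and cylindrical tangent cones. Mazzeo and Parker [MP] recently obtained such families in higher codimension. Their examples are stationary and are singular along a nearly straight curve. They point out that their hypothesis never holds for hypersurfaces.

### New results

We construct such families of hypersurfaces. They minimize area, and their singular sets can be prescribed.

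Fix $m\ge7$. For $(u,v,y)\in\mathbb R^m\times\mathbb R^m\times\mathbb R^k$ put
$$a=|u|,\qquad b=|v|,\qquad r^2=a^2+b^2,\qquad \Omega=\{r<1\}.$$
We call $\{r=0\}$ the *axis*.

**Theorem A.** *Let $\Gamma$ be a smooth closed embedded hypersurface in the open unit ball of $\mathbb R^d$, and let $\delta_0>0$. There is an area-minimizing boundary $M$ in the unit ball of $\mathbb R^{2m+1}\times\mathbb R^d$ such that:*

1. *$\operatorname{Sing}M=\{0\}\times\Gamma'$, where $\Gamma'$ is a Lipschitz hypersurface and a normal graph over $\Gamma$ of height less than $\delta_0$.*
2. *Every tangent cone at every singular point is congruent to $C'\times\mathbb R^{d-1}$, where $C'\subset\mathbb R^{2m+2}$ has an isolated singularity.*

*More precisely, write $y=(z,w)\in\mathbb R\times\mathbb R^d$. Then $M$ is the restriction of a minimizer in $\Omega$ with boundary $\{r=1,\ a^2-b^2+\varepsilon P(y)=0\}$. The conclusions hold for all small $\varepsilon>0$ and all $P$ in a nonempty open set of $C^{3,1}$ functions odd in $z$.*

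For example, every closed orientable surface is homeomorphic to the singular set of an area-minimizing hypersurface in a ball of $\mathbb R^{18}$.

**Theorem B.** *Let $W$ be a discrete group, finite or infinite, generated by reflections of $\mathbb R^k$, $k\ge2$. Let $Z_W$ be the set of points lying on at least two mirrors. There is an area-minimizing boundary in $\Omega$ whose singular set is exactly $\{0\}\times Z_W$.*

For example, the edge graph of the cubic lattice of $\mathbb R^3$ is a singular set in $\mathbb R^{17}$.

**Corollary C.** *For each $N\geq2$ there is an area-minimizing hypersurface near $0\in\mathbb R^{2m+2}$, singular only at $0$, whose germ is homeomorphic to that of*
$$|u|^2-|v|^2+\operatorname{Im}(y_1+iy_2)^N=0.$$
*These germs are pairwise non-homeomorphic.*

To my knowledge, only finitely many topological types of isolated singularities of minimizing hypersurfaces were known in each dimension.

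We do not identify $C'$, prove uniqueness of the tangent cones, or prove that $\Gamma'$ is smooth. Our families consist of symmetric hypersurfaces; Mazzeo and Parker expect that most unrestricted perturbations destroy the singular manifold. We also do not settle Simon's other question [Si], whether Euclidean singular sets can be fractal.

### Method

Choe and Hoppe [CH] solve a Dirichlet problem for a piece spanning flat edges of codimension two. They then extend the piece by $180^\circ$ rotations through the black cells of a checkerboard.

We use this idea in the orbit space $\{(a,b,y)\}$ of $G=O(m)\times O(m)$. If $s_\Pi$ is the reflection in a hyperplane $\Pi\subset\mathbb R^k$, then
$$R_\Pi(u,v,y)=(v,u,s_\Pi y)$$
induces the $180^\circ$ rotation about $\{a=b,\ y\in\Pi\}$. The hypersurface of Theorem B consists of the rotated copies of one piece lying in $\{b\ge a\}\times(\text{chamber})$.

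Where the edges through a point span the ambient space, a singularity is forced. This already happens in [CH, Theorem 2.1] for $n\ge4$: that hypersurface contains all cube edges at $(1,1,0,\dots,0)$, so it is not smooth there. We exploit this effect, and use no theorem of [CH].

The main difficulty is that reflection does not in general preserve area minimization. We therefore solve for all pieces at once, as a steep minimal graph in one more dimension, and prove that its zero level does not fatten in the limit. For uniqueness near quadratic cones with no $\mathbb R^k$ factor, see [NS].

The key estimate is a convexity maximum principle in the tradition of Korevaar [Ko] and Alvarez–Lasry–Lions [ALL]. Its conclusion resembles Andrews' noncollapsing [An]. Section 7 borrows ideas from De Silva–Savin [DS] and from Caffarelli's directional monotonicity [Ca].

### Background and notation

We use standard elliptic theory [GT], the boundary Harnack inequality in smooth domains, and the following facts.

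- Minimizing boundaries are compact. They converge with multiplicity one, and smoothly near regular points of the limit [Gi]. Near a smooth boundary point of the limit the convergence is $C^{2,1/2}$, provided the boundaries converge in $C^3$ ([Al] and Schauder estimates).
- A point is regular if some tangent cone is a hyperplane, or if $\nu\cdot e\ge c>0$ almost everywhere near it for a fixed vector $e$ [Gi].
- The points where no tangent cone splits off $\mathbb R^d$ form a set of dimension at most $d-1$ [Wh].
- The Simons cone $\{a=b\}\subset\mathbb R^{2m}$ is minimizing. Each side is foliated by the dilates of a smooth $G$-invariant minimizing hypersurface [BDG, HS]. We call these the *leaves*.

For a $G$-invariant boundary $M$, let $\nu$ be the inner unit normal, $A=\nabla\nu$, and $L=\Delta+|A|^2$. On $M^\circ=M\cap\{ab>0\}$ set
$$\alpha=\frac{\nu_a}{a},\qquad \beta=-\frac{\nu_b}{b},\qquad K=\alpha+\beta,\qquad \ell=\frac{ab}{r},\qquad \psi=K(ab)^{-3/2}.$$
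Thus $\alpha$ and $-\beta$ are the principal curvatures along the two orbit spheres, and $\ell^{-2}=a^{-2}+b^{-2}$.

## 2. The Dirichlet problem

**Lemma 2.1.** *Along the profile of a leaf, $a$ and $b$ increase together. As a function of either $a$ or $b$, $r^2$ has positive second derivative, including at the tip where $ab=0$. With the orientation $\alpha,\beta>0$, the curvature of the profile lies strictly between $-\beta$ and $\alpha$ away from the tip.*

*Proof.* By symmetry consider a leaf $b=\sigma(a)>a$ with $\sigma'(0)=0$. Put $\theta=\sigma\sigma'/a=\alpha/\beta$ and $\mu=m\theta-(m-1)$. Minimality reads
$$\sigma\sigma''=(m-1)(1+\sigma'^2)(1-\theta).$$
Hence $\mu(0)=0$ and
$$a\theta'=\sigma'^2\bigl(1+(m-1)(1-\theta)\bigr)-\mu .$$
At a point where $\theta=1$, the right side equals $a^2/\sigma^2-1<0$. So $\theta<1$ throughout.

It follows that $(a^m\mu)'\ge ma^{m-1}\sigma'^2$. Thus $\mu/\sigma'^2$ is positive, with a positive limit at $a=0$. In particular $0<\sigma'<1$ for $a>0$, so the profile is a global graph. Finally,
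$$\frac{d^2(r^2)}{da^2}=2(1+\sigma'^2+\sigma\sigma''),\qquad \frac{d^2(r^2)}{db^2}=\frac{2\mu(1+\sigma'^2)}{\theta\sigma'^2},$$
and the profile curvature is $(m-1)(\beta-\alpha)=\alpha-\mu\beta\in(0,\alpha)$. ∎

Let $S_c$ be the leaf, or the cone, that meets $r=1$ in $\{a^2-b^2=c\}$. Define $f_0=c$ on $S_c\cap\{r\le1\}$. This function is continuous, strictly increasing in $a$ and strictly decreasing in $b$. Fix $\eta>0$ so small that $f_0(2/5,1/4)>\eta$ and the tips of the $S_c$ with $|c|\le\eta$ lie in $\{r<1/8\}$.

Let $\mathcal P$ be the closed unit ball of $C^{3,1}(\mathbb R^k)$. For $P\in\mathcal P$ put $g=a^2-b^2+\varepsilon P(y)$. Below, "small $\varepsilon$ and large $\Lambda$" is always uniform in $P$.

For small $\varepsilon$, the functions
$$\Lambda\bigl(g\pm\tfrac12(1-r^2)\bigr)$$
are a supersolution and a subsolution of the minimal surface equation. Indeed, their Laplacians are $\Lambda(\mp2m+O(\varepsilon))$, and their Hessians have operator norm at most $3\Lambda$. Solve the Dirichlet problem with data $\Lambda g$ on bounded convex domains exhausting $\Omega$ [JS]. In the limit we get a solution $F$ between these barriers, with $F=\Lambda g$ on $\partial\Omega$.

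For fixed $\varepsilon,\Lambda$, these solutions form a compact family invariant under $y$-translations. In maximum principle arguments we may therefore assume that a supremum is attained, after replacing $P$ by a limit of translates.

In particular the comparison principle holds. So $F$ is unique between the barriers and inherits every symmetry or antisymmetry of $g$. Comparison with translates gives
$$|DF|\le C\Lambda,\qquad |D_yF|\le C\varepsilon\Lambda .\tag{2.1}$$
Schauder theory gives $F\in C^3(\overline\Omega)$.

On $\partial\Omega\cap\{u_1\ge0\}$ the barriers give $F_{u_1}\ge\Lambda u_1$. Apply the maximum principle and Hopf's lemma to $F_{u_1}$ in $\{u_1>0\}$, and argue likewise for $v_1$. This yields
$$F_a/a\ge c_\Lambda,\qquad -F_b/b\ge c_\Lambda>0\quad\text{in }\overline\Omega,\qquad |DF|\ge\Lambda\quad\text{on }\partial\Omega.\tag{2.2}$$
Let $\mathcal G=\{t=F\}$, viewed as the boundary of the subgraph. Then $\alpha,\beta>0$ on $\mathcal G^\circ$.

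**Lemma 2.2.** *Let $\varepsilon\to0$ and $\Lambda\to\infty$. Then $F/\Lambda\to f_0$ uniformly. If $t_0/\Lambda\to c\in[-\eta,\eta]$ and $y_0$ is arbitrary, then $\mathcal G-(0,0,y_0,t_0)$ converges to $S_c\times\mathbb R^{k+1}$. The convergence is smooth in $\{0<r<1\}$ and $C^{2,1/2}$ up to $r=1$.*

*Proof.* By comparison, $F$ is within $\varepsilon\Lambda$ of the solution $F^0$ for $P=0$, which is independent of $y$. The functions $F^0/\Lambda$ are equi-Lipschitz and minimize $\int\sqrt{\Lambda^{-2}+|Df|^2}$. Any limit is therefore a continuous function of least gradient on the ball, with boundary values $a^2-b^2$. Such a function is unique [SWZ], so the limit is $f_0$.

Hence the translated subgraphs converge to $\{f_0>c\}\times\mathbb R^{k+1}$. Minimal graphs over convex domains are minimizing, so the remaining assertions follow from the background facts. ∎

## 3. The two-ball inequality

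**Proposition 3.1.** *Let $\varepsilon$ be small and $\Lambda$ large. If $X\in\mathcal G^\circ$ and $X'\in\mathcal G$ both lie in $\{r<1/4,\ |t|<\eta\Lambda\}$, then*
$$-\tfrac12\alpha(X)|X'-X|^2\le\nu(X)\cdot(X'-X)\le\tfrac12\beta(X)|X'-X|^2.\tag{3.1}$$

*Proof.* Write $X=(u,x)$ with $x=(v,y,t)$, and let $\pi X=x$. On the convex set $D=\{|v|\le1/4,\ |t|\le\eta\Lambda\}$ define the continuous functions
$$\omega(x)=\min\{a^2:0\le a\le2/5,\ F(a,|v|,y)\ge t\},\qquad \Phi=\omega+|x|^2.$$
They are well defined because $F(2/5,|v|,y)>\eta\Lambda$. We claim that **$\Phi$ is convex**.

Granting this, let $\xi=(0,\tfrac12D\Phi(x))$. Convexity gives $|X'-\xi|\ge|X-\xi|$. The vector $X-\xi$ is normal to $\mathcal G$ and has $u$-component $u$, so it equals $\nu/\alpha$. This is the first inequality. The second follows by exchanging $u$ with $v$ and changing the signs of $t$ and $P$.

Suppose the claim fails along a sequence with $\varepsilon\to0$ and $\Lambda\to\infty$.

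*Step 1: the limit.* After translation as in Lemma 2.2, $\Phi$ converges locally uniformly to $\omega_c(v)+|x|^2$, where $\omega_c=\min\{a^2:f_0(a,|v|)\ge c\}$. This limit is strictly convex by Lemma 2.1.

Moreover, given points of $\partial D$, along a subsequence $\Phi$ is strictly convex in balls of fixed radius about them. Indeed, there $|v|=1/4$ or $c=\pm\eta$, so the vertex of the cone is not involved. There are three cases.

- If $\omega_c>0$ at the limit point, then $\Phi$ converges in $C^2$ to a function with positive Hessian.
- If $\omega_c$ vanishes nearby, then $\Phi=|x|^2$ nearby.
- Otherwise we are at a tip. There $\mathcal G$ expresses $b$ as a smooth function of $(a^2,y,t)$, with positive derivative in $a^2$, and these functions converge smoothly. Extend them to slightly negative $a^2$ and invert. This writes $\Phi$ as the maximum of $|x|^2$ and a function with positive Hessian.

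*Step 2: the worst violation.* Put $\tilde F=F+\delta(e^B-e^{Br^2})\ge F$. Take $B$ large and then $\delta$ small, both depending on $F$. Then $\tilde F$ is a strict supersolution and $\tilde F_a/a>0$.

For $x_1,x_2\in D$ with $|x_1-x_2|\le1$, and $\lambda\in[0,1]$, set
$$\bar x=\lambda x_1+(1-\lambda)x_2,\qquad \bar p=\lambda\Phi(x_1)+(1-\lambda)\Phi(x_2)-|\bar x|^2\ge0,$$
$$V=\bar t-\tilde F\bigl(\min\{\sqrt{\bar p},2/5\},|\bar v|,\bar y\bigr).$$
Since $\Phi$ is not convex, $\sup V>0$ for small $\delta$. We may assume that the supremum $V_0$ is attained. At a maximum, $\bar p<\omega(\bar x)$. Hence $x_1\neq x_2$, $0<\lambda<1$ and $0<\bar p<(2/5)^2$.

On the segment $[x_1,x_2]$, the function $\Phi$ is nowhere below its chord. Otherwise we could replace one endpoint by a point below the chord while keeping $\bar x$. This would decrease $\bar p$ and increase $V$. By Step 1 it follows that $|x_1-x_2|\to0$, and that eventually $x_1,x_2\notin\partial D$. So no constraint is active.

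*Step 3: the interior contradiction.* Choose $X_i=(u_i,x_i)$ with $|u_i|^2=\omega(x_i)$, and $Y=(\bar u,\bar x)$ with $|\bar u|^2=\bar p$. The graph $\tilde{\mathcal G}$ of $\tilde F+V_0$ passes through $Y$. Near $Y$, its subgraph has the form $\{|X|^2\ge\Psi(x)\}$ with $\Psi$ smooth. Maximality gives
$$\lambda'|X_1'|^2+(1-\lambda')|X_2'|^2\ge\Psi\bigl(\lambda'x_1'+(1-\lambda')x_2'\bigr)\tag{3.2}$$
for all $\lambda'$ near $\lambda$ and all $X_i'$ near $X_i$ in the closed subgraph of $F$. Equality holds at $(X_1,X_2,\lambda)$.

Moving the origin within $\{u=0\}$ adds the same affine function to both sides. We may thus assume $D\Psi(\bar x)=0$. Then $Y$ is an inner normal to $\tilde{\mathcal G}$. Varying $\lambda'$ gives $|X_1|=|X_2|=|Y|>0$. Varying $X_i'$ shows that $X_i$ lies on $\mathcal G$ and is normal to it.

Let $O_i$ be the linear reflection exchanging $Y$ and $X_i$. It maps $T_Y\tilde{\mathcal G}$ isometrically onto $T_{X_i}\mathcal G$. For $\tau\in T_Y\tilde{\mathcal G}$, the vector $\pi O_i\tau-\pi\tau$ is parallel to $\bar x-x_i$, hence to $x_1-x_2$.

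Move $X_i'$ along $\mathcal G$ with velocity $O_i\tau$. Move $\lambda'$ at the constant rate that gives the argument of $\Psi$ velocity $\pi\tau$. Differentiating (3.2) twice gives
$$\lambda\,\nabla^2_{\mathcal G}|X|^2(O_1\tau,O_1\tau)+(1-\lambda)\nabla^2_{\mathcal G}|X|^2(O_2\tau,O_2\tau)\ge D^2\Psi(\pi\tau,\pi\tau)=\nabla^2_{\tilde{\mathcal G}}|X|^2(\tau,\tau).$$
Take the trace, and let $n=\dim\mathcal G$. Since $\mathcal G$ is minimal, we get $2n\ge2n+2\vec H\cdot Y$, where $\vec H$ is the mean curvature vector of $\tilde{\mathcal G}$. But $\tilde F$ is a strict supersolution, so $\vec H\cdot Y>0$. This is a contradiction. ∎

## 4. Symmetric minimizers

**Lemma 4.1.** *On a $G$-invariant minimal hypersurface with $\alpha,\beta>0$ and $-\beta\le A\le\alpha$,*
$$C^{-1}\le\alpha/\beta\le C,\qquad |A|\le CK\le C/r.\tag{4.1}$$
*Let $\chi=\sum_i\cosh\bigl(\xi_i/(25s)\bigr)$, where the $\xi_i$ are some of the coordinates, centred at any point. Then $L(\psi\chi)<0$ wherever $\ell\le s$.*

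*Proof.* The eigenvalues $\alpha$ and $-\beta$ each have multiplicity at least $m-1$, and $\operatorname{tr}A=0$. This bounds $\alpha/\beta$ above and below. Since $\alpha\le1/a$ and $\beta\le1/b$, (4.1) follows.

Put $p=\nabla\log a$ and $q=\nabla\log b$. Both $|p\pm q|^2$ and $|p|^2+|q|^2$ are at most $\ell^{-2}$. Since $u_1$ and $v_1$ are harmonic,
$$\Delta a=\frac{m-1}a,\qquad\Delta b=\frac{m-1}b,\qquad \frac{\Delta(ab)^{-j}}{(ab)^{-j}}\le\frac{j(j+2-m)}{\ell^2}\quad(j>0).\tag{4.2}$$

Differentiating $\nu$ gives $\nabla\alpha=-(\alpha-A)p$ and $\nabla\beta=-(\beta+A)q$. The functions $\alpha u_1$ and $-\beta v_1$ are components of $\nu$, hence Jacobi fields. Therefore $L\alpha=-2\nabla\alpha\cdot p$ and $L\beta=-2\nabla\beta\cdot q$.

Write $\alpha-A=\frac K2(I+S)$ and $\beta+A=\frac K2(I-S)$, where $\|S\|\le1$. Then
$$|\nabla\log K|=\tfrac12|p+q+S(p-q)|\le\ell^{-1},$$
$$LK/K=|p|^2+|q|^2+S(p-q)\cdot(p+q)\le2\ell^{-2}.$$
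Using (4.2) with $j=3/2$, and $m\ge7$, we get
$$\ell^2L\psi/\psi\le2+3+\tfrac32\bigl(\tfrac72-m\bigr)\le-\tfrac14,\qquad \ell\,|\nabla\log\psi|\le\tfrac52.$$
The $\xi_i$ are harmonic, so $\ell^2L(\psi\chi)/(\psi\chi)\le-\frac14+\frac15+\frac1{625}<0$. ∎

**Proposition 4.2.** *For small $\varepsilon$ and every $P\in\mathcal P$ there is a $G$-invariant minimizing boundary $M=\partial E$ in $\Omega$ with the following properties.*

1. *$M$ is smooth off the axis and has boundary $\{r=1,\ g=0\}$. As $\varepsilon\to0$, it converges to the cylinder $\{a=b\}$, smoothly in $\{0<r<1\}$ and in $C^2$ up to $r=1$.*
2. *(3.1) holds on $M\cap\{r<1/4\}$. On all of $M^\circ$ we have $\alpha,\beta\ge c$ and $-\beta\le A\le\alpha$.*
3. *$|\nu\cdot e|\le C\varepsilon\psi$ for unit vectors $e\in\mathbb R^k$.*
4. *If $P\circ s_\Pi=-P$, then $R_\Pi$ preserves $M$ and exchanges its sides, and $M\cap\{y\in\Pi\}=\{a=b,\ y\in\Pi\}$.*

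*Proof.* Consider $\mathcal G^\circ\cap\{|t|\le\eta\Lambda\}$. There $-\beta\le A\le\alpha$. For $r<1/4$ this follows from (3.1). For $r\geq1/4$ it follows from Lemma 2.2, because in the limit the eigenvalues in directions orthogonal to the orbits lie strictly between $-\beta$ and $\alpha$.

Also $K\ge c$. For $r\ge1/5$ this follows from Lemma 2.2. If $K\to0$ at points with $r<1/5$, then (3.1) would put an open piece of $S_c\times\mathbb R^{k+1}$ in a hyperplane, which is impossible.

The Jacobi field $|\nu_t|=(1+|DF|^2)^{-1/2}$ is at most $1$, and at most $1/\Lambda$ on $r=1$ by (2.2). Given a point with $|t_0|\le\eta\Lambda/2$, form $\chi$ from the coordinates $(y-y_0,t-t_0)$ with $s=1$.

By Lemma 4.1, the quotient $|\nu_t|/(\psi\chi)$ has no interior maximum. It tends to $0$ as $ab\to0$ or $|y|\to\infty$. It is at most $C/\Lambda$ on $r=1$, and at most $Ce^{-c\Lambda}$ on $|t|=\eta\Lambda$. Hence, where $|F|\le\eta\Lambda/2$,
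$$|\nu_t|\le C\psi/\Lambda,\qquad\text{that is,}\qquad F_a/a-F_b/b\ge c\Lambda(ab)^{3/2}.\tag{4.3}$$

Now fix $\varepsilon$, and let $\Lambda\to\infty$ along a sequence for which $F/\Lambda\to f$ locally uniformly. The vector $(1/a,-1/b)$ is tangent to the quarter circles on which $r$ and $y$ are constant. By (2.2) and (4.3), $f$ is monotone on each such circle, and strictly monotone where $|f|<\eta/2$. So $f$ has at most one zero on each circle, and $\{f=0\}$ is a null set.

The subgraphs of $F$ therefore converge to $E\times\mathbb R$, where $E=\{f>0\}$. In particular $E$ is minimizing. Properties 1–3 follow from Lemma 2.2, (2.1), (3.1), (4.1) and (4.3). In case 4 we have $f\circ R_\Pi=-f$, so over $\Pi$ the unique zero on each circle is at $a=b$. ∎

## 5. Singular points on a mirror

Call a $G$-invariant minimizing boundary *pinched* if it is smooth off the axis, has $\alpha,\beta>0$, and satisfies (3.1). By (4.1), a tangent cone at a singular point of a pinched boundary is again pinched. Here $\alpha,\beta$ cannot vanish in the limit, since (3.1) would then make the cone a hyperplane.

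The slices $y=\text{const}$ of $M^\circ$ consist of *profile curves*, along which
$$d(b^2)/d(a^2)=\alpha/\beta\in[C^{-1},C].\tag{5.1}$$

**Lemma 5.1.** *Let $M$ be pinched. Near an axis point $(0,0,y_0)$, let $\phi$ be continuous and positive on $M\cap\{r>0\}$ and superharmonic on $M^\circ$. Then $\phi\ge c>0$ near that point. In particular, an axis point of $M$ is regular if $\nu\cdot e>0$ on $M^\circ$ near it.*

*Proof.* The function $\zeta=kr^2+\delta^2-|y-y_0|^2$ is subharmonic on $M$, and $1/(ab)$ is superharmonic by (4.2). For small $\delta$, choose $c>0$ with $c\zeta\le\phi$ on $M\cap\{r=\delta,\ \zeta\ge0\}$. The maximum principle gives $c\zeta\le\phi+\delta'/(ab)$ on $M^\circ\cap\{r\le\delta,\ \zeta\ge0\}$ for every $\delta'>0$. Let $\delta'\to0$.

For the last assertion, note that $\nu\cdot e$ is superharmonic. It is positive at all nearby points with $r>0$ by the strong maximum principle. ∎

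Write $y=(z,w)\in\mathbb R\times\mathbb R^d$. Call $M$ *odd* if $R_{\{z=0\}}$ preserves it and exchanges its sides.

An odd $M$ contains $\Sigma=\{a=b>0,\ z=0\}$. If $M$ is also pinched, then $M^\circ\cap\{z=0\}=\Sigma$ near the axis, because $\alpha>0$ allows only one crossing of each line in the $a$-direction. Thus $M^+=M^\circ\cap\{z>0\}$ is one side of the hypersurface $\Sigma\subset M^\circ$. Note that $\nu\cdot e=0$ on $\Sigma$ for $e\in\mathbb R^d$.

We need two observations about a pinched odd cone $T$.

- $T^+$ is connected. Follow a profile curve to infinity and rescale. By (5.1) we approach the connected orbit $\{a=b,\ r=1,\ y=0\}$, near which $T^+$ is a collar of $\Sigma$.
- The set $\{ab=0\}$ has ambient codimension $m$. By a covering argument, $\{\ell\le2s\}$ has area $O(s^{m-1})$ in the link of $T$. So there are cutoffs $\zeta_s$, equal to $0$ for $\ell\le s$ and to $1$ for $\ell\ge2s$, with $\int|\nabla\zeta_s|^2=O(s^{m-3})$ on the link.

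On a link write $Q(\vartheta)=\int|\nabla\vartheta|^2-|A|^2\vartheta^2$. For a $G$-invariant function $\phi$ vanishing on $\Sigma$, let $q_\phi(s)$ be the value of $s|\nabla\phi|$ on $\Sigma\cap\{r=s,\ w=0\}$.

**Lemma 5.2.** *Let $T=T_0\times\mathbb R^d$ be a pinched odd cone. There is no positive $G$-invariant Jacobi field $J$ on $T^+$ that vanishes on $\Sigma$ and has $q_J(s)\ge1$ for all $s\ge1$.*

*Proof.* We first show that $Q$ is negative on some compactly supported function on the link of $T_0^+$.

If $\nu_z\equiv0$, then $T=\{a=b\}$. There $L(z/r)=2z/r^3$, so $Q(\zeta_sz/r)<0$ for small $s$.

Otherwise $\nu_z$ changes sign on $T_0^+$. If it did not, oddness and the strong maximum principle would give it a strict sign on $T^\circ$, and Lemma 5.1 would make $T$ a hyperplane. Since $\nu_z$ is constant on $\Sigma$, one of the nonzero functions $\vartheta_0=(\pm\nu_z)_+$ vanishes on $\Sigma$. It satisfies
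$$Q(\zeta_s\vartheta_0)=\int\vartheta_0^2|\nabla\zeta_s|^2\to0.$$
If $Q$ were nonnegative, the Cauchy–Schwarz inequality would make $\vartheta_0$ a weak solution of the Jacobi equation. This contradicts the strong maximum principle.

Hence some smooth compact domain $I$ in the link of $T_0^+$ has a first Dirichlet eigenfunction $\vartheta\geq0$ with $(\Delta+|A|^2)\vartheta=\mu\vartheta$ and $\mu>0$. Shrinking $I$, we may assume $\mu<(m-1)^2$.

Let $\rho^2=r^2+z^2$. Since $\dim T_0=2m$,
$$L(\rho^{-\kappa}\vartheta)=\bigl(\kappa^2-(2m-2)\kappa+\mu\bigr)\rho^{-\kappa-2}\vartheta.$$
Take $\kappa\in(0,m-1)$ to be a root of the bracket. Then $\rho^{1-m}\vartheta$ is a supersolution, and
$$B_R=(R/\rho)^\kappa\,\vartheta\,\Bigl(1+\frac{d\cdot\rho^2-|w|^2}{R^2}\Bigr)$$
is a subsolution.

Suppose $J$ exists. By scale invariance and the interior and boundary Harnack inequalities, $J\ge c$ on $RI\times\{|w|^2\le(1+d)R^2\}$ for every $R\ge1$. The maximum principle holds for $L$ because $J>0$. It gives
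$$c'B_R\le J+\delta\rho^{1-m}\vartheta$$
over $I$ for $0<\rho<R$ and every $\delta>0$, with $c'>0$ independent of $R$ and $\delta$. Letting $\delta\to0$ and then $R\to\infty$ gives $J=\infty$, a contradiction. ∎

**Blow-up procedure.** Let $M$ be pinched and odd near a singular point $0$. Let $\phi>0$ be $G$-invariant on $M^+$ and vanish on $\Sigma$. Assume that $\Delta\phi+U\phi=0$, where $U=|A|^2$ or $U=(m-1)/(ab)$. Hopf's lemma gives $q_\phi>0$.

Suppose $\liminf_{s\to0}q_\phi(s)=0$. Choose $s_j\to0$ with $q_\phi(s_j)\to0$ and $q_\phi\ge q_\phi(s_j)$ on $[s_j,s_0]$. Along a subsequence, $M/s_j$ converges to a tangent cone $T$. By the Harnack inequalities, $\phi(s_j\,\cdot)/q_\phi(s_j)$ subconverges to a positive solution $J$ on $T^+$. It vanishes on $\Sigma$ and satisfies $q_J(s)\ge1$ for $s\ge1$.

**Proposition 5.3.** *Let $M$ be pinched and odd near a singular point $0$. Suppose that $\nu\cdot e>0$ on $M^+$ for all $e$ in a nonempty open subset of $\mathbb R^d$. Then every tangent cone at $0$ has the form $C'\times\mathbb R^{d-1}$, where $C'$ has an isolated singularity.*

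*Proof.* Fix such an $e$ and put $\phi=\nu\cdot e$.

*Step 1: $\phi$ does not vanish identically on any tangent cone.* Otherwise $\liminf q_\phi=0$, and the blow-up procedure gives $T$ and $J$. Since $q_\phi(s_j)\to0$, we have $\nu\cdot e=0$ on $T^+$. Also $\nu\cdot e'\ge0$ on $T^+$ for all $e'$ near $e$. So $T$ is $\mathbb R^d$-invariant, contradicting Lemma 5.2.

*Step 2: splitting.* Let $T$ be any tangent cone. By Step 1, $\phi>0$ on $T^+$. For $e'\in\mathbb R^d$ put $\phi'=\nu\cdot e'$. By Hopf's lemma, $\phi'/\phi$ is smooth up to $\Sigma$. On the link of $T^+$,
$$\int\phi^2|\nabla(\zeta_s\phi'/\phi)|^2=Q(\zeta_s\phi')=\int\phi'^2|\nabla\zeta_s|^2\to0.$$
So $\phi'/\phi$ is constant. The linear map $e'\mapsto\nu\cdot e'$ therefore has rank one, and $T=C'\times\mathbb R^{d-1}$.

*Step 3: regularity of $C'$.* Axis points of $T$ with $z\ne0$ are regular by Lemma 5.1. Suppose an axis point with $z=0$, outside the factor $\mathbb R^{d-1}$, were singular. A tangent cone of $T$ at that point would be $\mathbb R^d$-invariant. This contradicts Step 1 applied to $T$. ∎

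## 6. Proofs of Theorem B and Corollary C

Fix an open chamber $\mathcal C$ of $W$. Choose $P\in\mathcal P$ positive on $\mathcal C$ and odd under every reflection in $W$. For example, take a rapidly convergent sum of bump functions in $\mathcal C$ and extend it by antisymmetry. Let $M$ be given by Proposition 4.2. Only axis points can be singular, and there are three cases.

**Points over $\mathcal C$.** By (4.2), $\phi=b-a$ satisfies
$$\Delta\phi+\frac{m-1}{ab}\,\phi=0\quad\text{on }M^\circ.\tag{6.1}$$
Form $\chi$ from the coordinates $y$, with $s=1$. Since $1/(ab)\le1/(2\ell^2)$, (4.2) shows that $\chi/(ab)$ is a strict supersolution of (6.1).

Over $\mathcal C$, the quotient $ab\,\phi/\chi$ is positive at $r=1$. It tends to zero at the walls, at $ab=0$ and at infinity. Hence $\phi\ge0$ there. Every profile curve reaches $r=1$, so the strong maximum principle gives $\phi>0$. Since $\phi\le r$, Lemma 5.1 shows that $M$ misses the axis over $\mathcal C$.

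**Points on exactly one mirror.** Take the point to be $0$, with $\mathcal C$ locally equal to $\{z>0\}$. Suppose it is singular. Since $q_\phi(s)\le2s$, the blow-up procedure applies to $\phi$ and gives $T$ and $J$.

On $T^+$, the functions $z$ and $b-a\ge0$ are homogeneous of degree one and vanish on $\Sigma$. The first is harmonic and the second solves (6.1). Green's identity on the link, with the cutoffs $\zeta_s$, gives
$$\int\frac{z(b-a)}{ab}=0.$$
Thus $T=\{a=b\}$. On this cylinder $(m-1)/(ab)=|A|^2$, so $J$ is a Jacobi field. This contradicts Lemma 5.2.

**Points on two distinct mirrors $\Pi,\Pi'$.** Here $M$ contains $\{a=b\}\times(\Pi\cup\Pi')$. The segments in this set through the point span the ambient space. So the point is singular.

This proves Theorem B. ∎

*Proof of Corollary C.* Let $P_N=\operatorname{Im}(y_1+iy_2)^N$. Let $W$ be the dihedral group whose mirrors form $\{P_N=0\}$, with $P_N>0$ on $\mathcal C$. Then $\operatorname{Sing}M=\{0\}$.

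The coordinates $\xi=a^2-b^2$ and $\tau=2ab$ identify the $(a,b)$-quadrant with the half-plane $\tau\ge0$. By (5.1), each slice of $M$ is a single curve running from $\tau=0$ to the unique boundary point at $r=1$. These curves depend continuously on $y$, and $\tau$ increases strictly along them. So near the origin $M=\{\xi=\Theta(\tau,y)\}$ with $\Theta$ continuous. By the preceding proof, $\Theta(0,y)$ and $-P_N(y)$ have the same sign and the same zeros.

For each $(\tau,y)$, consider the increasing map of the $\xi$-line that sends
$$\Theta(\tau,y)-\Theta(0,y)\mapsto0,\qquad \Theta(\tau,y)\mapsto-P_N(y),$$
is affine between these two points, and is a translation on either side. Together these maps form a homeomorphism that preserves both edges of the quadrant. It lifts to a $G$-equivariant homeomorphism of germs taking $M$ to the model.

The model is weighted homogeneous. Each of its two sides is homotopy equivalent to the join of $S^{m-1}$ with $N$ points, which is a wedge of $N-1$ spheres of dimension $m$. By Alexander duality, the link has $m$-th Betti number $2(N-1)$. So $H_{m+1}(M,M\setminus\{0\})$ has rank $2(N-1)$, which determines $N$. ∎

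## 7. Proof of Theorem A

### Choice of boundary data

Orient $\Gamma$ by a smooth defining function. We may assume that its closed $\delta_0$-neighbourhood $\mathcal T$ is tubular and lies in the open unit ball.

Approximate the defining function in $C^1$ on the closed unit ball by a trigonometric polynomial $h$. We can arrange that $h$ has positive derivative along the normal segments of $\mathcal T$. We can also arrange that $h$ has the sign of the defining function at distance at least $\delta_0/2$ from $\Gamma$. Put $p(z,w)=h(w)\sin z$. In the closed unit ball, $Dp$ vanishes only where $z=0$ and $h=0$.

On the cylinder $\{a=b\}$, the Jacobi operator on invariant functions is
$$L=\partial_r^2+\frac{2m-2}r\partial_r+\frac{2m-2}{r^2}+\Delta_y.$$
Let $\gamma\in(1,2)$ solve $\gamma^2-(2m-3)\gamma+2m-2=0$. Then $r^{-\gamma}\hat p(r,y)$ is a Jacobi field exactly when
$$\hat p_{rr}+\frac{2m-2-2\gamma}r\hat p_r+\Delta_y\hat p=0.$$
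Solve this for each Fourier mode by a power series in $r^2$. We get a smooth periodic solution, odd in $z$, with $\hat p(0,\cdot)=p$. Put $P_0=\hat p(1,\cdot)$, and scale $h$ so that $P_0$ lies in the interior of $\mathcal P$.

Consider any sequence with $\varepsilon\to0$ and $P\to P_0$ in $\mathcal P$, each $P$ odd in $z$. Let $M$ be the corresponding minimizers from Proposition 4.2. It suffices to prove the conclusions of Theorem A for all late terms of every such sequence.

For a unit vector $e\in\mathbb R^k$, consider the Jacobi field $\phi=\nu\cdot e/\varepsilon$. It satisfies $|\phi|\le C\psi$. Differentiating the equation of $\partial M$ gives $\phi=K\,\partial_eP/4$ at $r=1$, where $K\to2$. So $\phi$ subconverges to a Jacobi field on the cylinder that is $O(r^{-4})$ and has boundary values $\partial_eP_0/2$.

There is only one such field, because $r^{-5}\sum_i\cosh y_i$ is a strict supersolution for $0<r\le1$. Therefore
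$$\phi\to\tfrac12r^{-\gamma}\partial_e\hat p\quad\text{smoothly on compact subsets of }\{0<r<1\}.\tag{7.1}$$

### Positivity up to the axis

**Lemma 7.1.** *Assume one of the following:*

- **(I)** *$\partial_ep(y_0)>0$;*
- **(II)** *$y_0=(0,w_0)$, $e\in\mathbb R^d$ and $\partial_eh(w_0)>0$.*

*Let $M'=M^\circ$ in case (I) and $M'=M^+$ in case (II). There is $\delta>0$ such that, for all late terms, $\nu\cdot e>0$ on $M'\cap\{r<\delta,\ |y-y_0|<\delta\}$.*

*Proof.* Choose a small $\delta$ such that on $\{r\le3\delta,\ |y-y_0|\le3\delta\}$ we have $\partial_e\hat p\ge c$ in case (I), and $\partial_z\partial_e\hat p\ge c$ in case (II). Let
$$\mathcal N=M'\cap\{r\le2\delta,\ |y-y_0|\le2\delta,\ \phi<0\}.$$
By (7.1), $\sup_{\mathcal N}r\to0$. In case (II) this also uses $\phi=0$ on $\Sigma$. Suppose that, along a subsequence, $\mathcal N$ contains a point with $|y-y_0|<\delta$.

*Step 1: choice of a point.* From the current point $X\in\mathcal N$, move to a point $X'\in\mathcal N$ with $\ell(X')>2\ell(X)$ and $|y'-y|\le\sqrt{\ell(X')}$, as long as one exists. The process stops, and the total displacement in $y$ is at most $C\sup_{\mathcal N}\sqrt\ell\to0$.

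Call the last point $X_*$, and put $\ell_*=\ell(X_*)\to0$. Then
$$X\in\mathcal N,\quad |y-y_*|\le\sqrt{\ell(X)}\quad\Longrightarrow\quad\ell(X)\le2\ell_*.\tag{7.2}$$

*Step 2: the negative part is tiny.* By (7.2), $\ell\le2\ell_*$ on $\mathcal N\cap\{|y-y_*|\le\sqrt{\ell_*}\}$. On this set apply Lemma 4.1, forming $\chi$ from $y-y_*$ with $s=2\ell_*$.

The quotient $-\phi/(\psi\chi)$ vanishes where $\phi=0$, and tends to $0$ as $ab\to0$. It is at most $Ce^{-c/\sqrt{\ell_*}}$ where $|y-y_*|=\sqrt{\ell_*}$. So this bound holds on the whole set. Since $\psi\le C\ell^{-4}$,
$$-\phi\le\tau:=C\ell_*^{-4}e^{-c/\sqrt{\ell_*}}\quad\text{on }\mathcal N\cap\{\ell\ge\ell_*/2,\ |y-y_*|\le2\ell_*\}.\tag{7.3}$$

*Step 3: a Harnack chain.* Follow the profile curve from $X_*$ out to $r=\delta$. Along it $\ell$ increases. By (5.1), its length element divided by $\ell$ is at most $C\,d\log(ab)$.

Fix a small $c_1>0$. The curve is covered by a chain of at most $C\log(1/\ell_*)$ intrinsic balls of radius $c_1\ell$ centred on it, each centre lying in the half-size ball about the preceding one. By (4.1), after rescaling, these balls and their intersections with $\Sigma$ have uniformly bounded geometry.

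The function $\ell$ is 1-Lipschitz. So each point $X$ of these balls satisfies $\ell(X)\ge\ell_*/2$ and $|y-y_*|\le\ell(X)$. By (7.2) and (7.3), $\phi\ge-\tau$ on the part of each ball lying in $M'$.

Let $\mathsf d=1$ in case (I), and $\mathsf d=\min\{1,\operatorname{dist}_M(\cdot,\Sigma)/\ell\}$ in case (II). In each ball intersected with $M'$, write $\phi=\phi_1-\phi_2$, where $\phi_1,\phi_2\ge0$ are the Jacobi fields with boundary values $\phi_+,\phi_-$. In the half-size ball, $\phi_2\le C\tau\mathsf d$, and $\phi_1/\mathsf d$ satisfies a Harnack inequality.

The values $q_i$ of $\phi/\mathsf d$ at consecutive centres therefore satisfy
$$q_{i+1}\ge q_i/C-C\tau.$$
Start at $r=\delta$, where $q_0\ge c$ by (7.1). At $X_*$ we get $\phi/\mathsf d\ge c\ell_*^{\,C}-C\tau>0$ for late terms. This contradicts $X_*\in\mathcal N$.

Thus $\phi\ge0$ in the stated region. The strong maximum principle along profile curves gives $\phi>0$. ∎

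### The singular set

For each $w_0\in\mathcal T$, choose a basis $e_1,\dots,e_d$ of $\mathbb R^d$ with $\partial_{e_i}h(w_0)>0$. Choose it so that its open positive cone $\mathcal K$ contains the direction of the normal segment through $w_0$.

Lemma 7.1(II) gives a convex neighbourhood of the axis point over $(0,w_0)$ in which $\nu\cdot e>0$ on $M^+$ for all $e\in\mathcal K$. Shrink it so that $\mathcal K$ contains the directions of all normal segments meeting it. Finitely many such neighbourhoods cover $\{0\}\times\mathcal T$. In them, axis points with $z\ne0$ are not singular, by Lemma 5.1 and oddness.

Lemma 7.1(I) and Lemma 5.1 cover the rest of the axis in the closed unit ball. With $e=\pm e_z$, they also cover the points over $(0,w)$ with $\operatorname{dist}(w,\Gamma)\ge\delta_0/2$. By compactness, finitely many applications suffice.

So for late terms the singular set in the unit ball is $\{0\}\times\Gamma'$, where $\Gamma'$ is a compact subset of the interior of $\mathcal T$. Proposition 5.3 now gives assertion 2 of Theorem A. It follows that $\dim\Gamma'\le d-1$, so $\Gamma'$ has empty interior.

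The axis point over each $(0,w)$ lies in $M$. If it is regular, then $\nu=\pm e_z$ there, because $M\supset\{a=b,\ z=0\}$. Let $U_\pm$ be the corresponding open sets of $w$. Each normal segment of $\mathcal T$ begins in $U_-$ and ends in $U_+$.

In each of our neighbourhoods, $\mathbf 1_E$ is nondecreasing on $\{z>0\}$ in every direction $e\in\mathcal K$. So if $w\in U_+$, every blow-up of $E$ at $w+e$ contains $\{z>0\}$. By oddness it equals that half-space, and hence $w+e\in U_+$. In the same way, $w+e\in U_-$ implies $w\in U_-$.

It follows that $\Gamma'$ meets each normal segment in a nonempty closed interval. Suppose two points $w,w'\in\Gamma'$ in one neighbourhood had $w'-w\in\mathcal K$. Then all points near their midpoint would lie in neither $U_+$ nor $U_-$, and $\Gamma'$ would have interior. So no such pair exists.

Each interval is therefore a single point. Being compact, $\Gamma'$ is a continuous normal graph over $\Gamma$. Its short chords avoid the open cones $\mathcal K$, so it is a Lipschitz hypersurface. This proves Theorem A. ∎
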